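# Adiabatic limits of Hermitian Yang–Mills metrics on torus-fibred Calabi–Yau manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study Hermitian Yang–Mills metrics on a Calabi–Yau manifold whose Ricci-flat metrics collapse the fibres of an abelian fibration. The dimension, the rank and the singular fibres are arbitrary. We prove smooth compactness off a subvariety of the base when the limiting spectral cover is reduced. For a fixed bundle whose spectral cover is generic in codimension one, we prove that the whole family of metrics converges, exponentially fast if the base is a curve. For Friedman–Morgan–Witten bundles we compute the limit.

## 1. Introduction

Fu [Fu, Question 1] asked for the limit of the normalized Hermitian Yang–Mills (HYM) metrics of a stable bundle on a Calabi–Yau manifold in a large Kähler limit. Fukaya [Fk, Conjecture 5.5] predicted that, off a set of real codimension two in the base, such connections have bounded curvature and become flat on the fibres. The best previous results are these.

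* Fu and Zhang [FZ], completing [Fu], treat rank two bundles on a flat product of two elliptic curves. They show that the HYM metric is everywhere exponentially close to an explicit glued metric. They describe this case as a model for the problem on K3 surfaces.
* Datar, Jacob and Zhang [DJZ], following [DJ], treat elliptic K3 surfaces with a section and singular fibres of types $I_1$ and $II$. Assuming that the limiting spectral cover is nondegenerate, they obtain curvature bounds and subsequential $L^p_1$ convergence modulo gauge, away from finitely many fibres.

For earlier work on tori see [Ni]. For the analogous problem for Hitchin's equations see [MSWW, MS]. I know of no previous proof that the metrics converge on a K3 surface, and of no compactness theorem in dimension at least three that allows singular fibres.

### Setting

Let $X$ be a projective $n$-fold with trivial canonical bundle. Let $\pi:X\to B$ be a surjection with connected fibres onto a normal projective variety of dimension $0<m<n$. Assume that the general fibre is an abelian variety, of dimension $d=n-m$. Write $X_U=\pi^{-1}(U)$, and let $B^{sm}$ be the set of smooth points of $B$ over which $\pi$ is smooth. We omit $\pi^*$ from the notation.

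Let $\omega_B$ be the Fubini–Study form of $\mathcal O_B(1)$. Let $(A,h_A)$ be an ample line bundle on $X$ with curvature $\omega_A>0$. With $dd^c=\frac{i}{2\pi}\partial\bar\partial$, the collapsing Ricci-flat metrics are
$$\omega_t=\omega_B+t\omega_A+dd^c\varphi_t,\qquad \omega_t^n=\mathrm{vol}_t\cdot\mu,\qquad \int\varphi_t\,d\mu=0 .$$
Here $\mu$ is the Calabi–Yau probability measure. Over $B^{sm}$ they converge as $t\to0$ to a Kähler metric $\omega_{can}$ on the base.

Over a small ball $U\subset B^{sm}$, real lattice coordinates $y$ identify $X_U$ with $U\times\mathbb T$, where $\mathbb T=\mathbb R^{2d}/\mathbb Z^{2d}$ acts holomorphically. For a suitable zero section, $\omega_A$ is $dd^c$-cohomologous on $X_U$ to a form $\omega_F$ with constant coefficients in the $dy_j$ [GTZ, §3]. The *leaves* $y=\mathrm{const}$ do not depend on these choices.

All bundles $V$ below have rank $r$ and $c_1(V)=0$. Let $B^\circ\subset B^{sm}$ be the set over which $V|_{X_b}$ is a sum of $r$ distinct elements of $\mathrm{Pic}^0(X_b)$. The condition says that the Fourier–Mukai transform consists of $r$ distinct reduced points, so it is Zariski open in algebraic families. We assume $B^\circ\neq\emptyset$ and put $X^\circ=X_{B^\circ}$.

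Locally over $B^\circ$ we have $V=\bigoplus L_i$. The $L_i$ form an unramified cover $S^\circ\subset\mathrm{Pic}^0(X^\circ/B^\circ)$. It extends to the finite *spectral cover*
$$p:S=\operatorname{Spec}_B\pi_*\mathcal End\,V\longrightarrow B .$$

A *model metric* on $L_i$ is a metric that is flat along the fibres and along the leaves. A metric on $V|_{X^\circ}$ is *semi-flat HYM* if it is locally an orthogonal sum $\bigoplus e^{f_i}\kappa_i$, with $\kappa_i$ model metrics and $f_i$ harmonic functions on $(U,\omega_{can})$.

### Results

**Theorem 1 (compactness).** Let $V_j$ belong to a bounded family of bundles, and let $H_j$ be HYM metrics on $V_j$ for $\omega_{t_j}$, with $t_j\to0$. Suppose that over a nonempty Zariski open set $B^*\subset B^{sm}$ the covers $S^\circ_j$ converge locally uniformly to a cover with $r$ distinct sheets. Then, after passing to a subsequence, the following hold over compact subsets of a nonempty Zariski open subset of $B$.

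1. The curvatures and all their covariant derivatives are bounded with respect to $\omega_A$.
2. The curvatures along the fibres are $O(e^{-c/\sqrt{t_j}})$.
3. Modulo unitary gauge, the connections converge smoothly to the Chern connection of a semi-flat HYM metric, with the limiting spectral cover.

For bounded families, this extends the version of Fukaya's conjecture in [DJZ] to all dimensions and all singular fibres.

**Theorem 2 (convergence).** Fix $V$ with $S$ irreducible.

1. $V$ is stable for small $t$. Normalize its HYM metrics $H_t$ so that $\det H_t$ is a fixed flat metric. Then $H_t$ and $H_t^{-1}$ are bounded in $C^\infty_{loc}(X^\circ)$ as $t\to0$, and every limit is semi-flat HYM.
2. Suppose that $S$ is smooth in codimension one. If $m\ge2$, suppose also that $p$ is unramified over the general point of each divisorial component of $B\setminus B^{sm}$. Then $H_t$ converges in $C^\infty_{loc}(X^\circ)$ to a single metric $H_\infty$ as $t\to0$.

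**Theorem 3 (rate).** If $m=1$ and $S$ is smooth and connected, then for every compact $K\subset X^\circ$ and every $k$,
$$\|H_t-H_\infty\|_{C^k(K)}\le Ce^{-c/\sqrt t}.$$

This applies to every projective elliptic K3 surface, in every rank.

**Theorem 4 (the limit).** In Theorem 2(2), suppose that $B$ and $S$ are smooth and that $\pi$ has irreducible fibres and a section $\Sigma$. Suppose that fibrewise inversion extends to an automorphism of $X$ preserving $A$. Write $V|_\Sigma=p_*\mathcal N$. Let $h_1$ be a smooth metric on the line bundle $\mathcal N$, and let $s_R$ define the ramification divisor of $p$.

Then $H_\infty$ is the orthogonal sum of the fibrewise flat metrics on the $L_i$ whose restriction to $\Sigma$ is
$$h_{\mathcal N}=e^f\,h_1/|s_R| .$$
Up to a constant, $f$ is determined by three conditions: $h_{\mathcal N}$ has zero mean curvature for $p^*\omega_{can}$ on $S^\circ$; $f$ has at most logarithmic growth; and $f$ is locally bounded off a subvariety of codimension two.

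If $m=1$, this says that $h_{\mathcal N}$ is the flat metric of the $\mathbb Q$-line bundle $\mathcal N\otimes K_S^{-1/2}\otimes p^*K_B^{1/2}$.

Theorem 4 covers the bundles of [FMW] on smooth Weierstrass Calabi–Yau manifolds, in particular threefolds. Here the defining spectral divisor should be smooth, connected, finite over $B$, and not branched along a component of the discriminant. It acts on $V$, so by normality it equals $S$. In Fu's example $t\asymp\epsilon^2$, and the limit is the Fourier–Mukai transform of the flat metric on his line bundle $\mathcal F$.

I do not treat non-reduced limiting covers, so Fukaya's conjecture is not settled in full. Nor do I describe $H_t$ at the singular and branch fibres.

### The main idea

No precise description of $\omega_t$ near the singular fibres is available in general, so we avoid gluing. A fibrewise translation $\tau$ preserves the Calabi–Yau volume form. The arithmetic–geometric mean inequality therefore gives
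$$\operatorname{tr}_{\omega_t}(\tau^*\omega_t-\omega_t)\ge0 .$$
For a suitable multivalued $\tau$, the form $(\tau^*\omega_t-\omega_t)/t$ is the curvature of a power of $L_i$, up to a twist from the base. This gives a barrier valid up to all the singular fibres.

## 2. Known results used

Write $\Theta=\frac i{2\pi}F$, $\Lambda_t=\operatorname{tr}_{\omega_t}$ and $\Delta_t=\Lambda_tdd^c$. The measure $\mu$ induces Haar measure on the smooth fibres, and $\langle f\rangle$ denotes the fibre average. Put $\psi_t=(\varphi_t-\langle\varphi_t\rangle)/t$. Constants are independent of $t$.

**(F1)** [To1, To2, EGZ, DP, DZ] The diameters of $\omega_t$ are bounded, $\omega_t\ge c\,\omega_B$, and $|\varphi_t|\le C$. The $\varphi_t$ converge in $L^1$ to a continuous function $\varphi_0$ on $B$. We have $\omega_{can}=\omega_B+dd^c\varphi_0$, and $\omega_{can}^m$ is a constant multiple of $\pi_*\mu$. In particular, $|\Delta_t\chi|\le C_\chi$ for smooth functions $\chi$ on $B$.

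**(F2)** [GTZ, Theorem 1.1 and §4] Over $B^{sm}$, $\omega_t\to\omega_{can}$ in $C^\infty_{loc}$. On the universal cover $U\times\mathbb C^d$ of $X_U$, with the fibre coordinates multiplied by $\sqrt t$, the forms $\omega_t$ are locally uniformly positive and bounded in $C^\infty_{loc}$. Hence the usual local estimates for $\Delta_t$, including Harnack's inequality, hold uniformly on $X_U$.

**(F3)** [STZ, Sz] The Gromov–Hausdorff limit of $(X,\omega_t)$ is mapped homeomorphically onto $B$ by the limit of $\pi$. Thus $d_{\omega_t}(x,x')\to0$ uniformly as $t\to0$ and $d_B(\pi x,\pi x')\to0$. We need this only for reducible fibres.

**(F4)** [LY, LS] Consider a closed manifold with $\mathrm{Ric}\ge0$, diameter at most $R$, and its normalized volume measure. With dimensional constants $C$:

* (a) If $\Delta f\ge-1$, then $\sup f\le\int f+CR^2$.
* (b) In $L^1$ and in $L^\infty$, $\|f-\int f\|\le CR^2\|\Delta f\|$ and $\|\nabla f\|\le CR\|\Delta f\|$.
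* (c) If $\Delta f\ge-a$ on $B(x,\varrho)$, with $a\geq 0$, then $f(x)\le C_{R,\varrho}\int_{B(x,\varrho)}f_++Ca\varrho^2$.

**(F5)** [BS; JW, Theorem C.1] Suppose that a Kähler metric and a Hermitian metric $H_0$ have bounded geometry on a ball. If $H_0h$ is HYM and $C^{-1}\le h\le C$, then all derivatives of $h$ are bounded on a smaller ball.

## 3. From uniform bounds to exponential decoupling

We write $O_{\exp}$ for a quantity whose $C^k$ norm on each compact set is at most $Ce^{-c/\sqrt t}$, for every $k$. In this section $t$ may be restricted to a sequence, and $U\subset B^{sm}$ is a small ball.

Let $L\to X_U$ be a line bundle that is fibrewise in $\mathrm{Pic}^0$. The map $v\mapsto[\iota_v\omega_F]$ identifies vertical holomorphic vector fields with $H^1(X_U,\mathcal O)$. Hence $L\cong(\underline{\mathbb C},\bar\partial+\iota_v\omega_F)$ for some $v$. The standard metric on $\underline{\mathbb C}$ has connection form $\sum a_j(z)dy_j$. It is therefore a model metric, and $\mathbb T$ acts on it by holomorphic isometries.

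Any other model metric differs from this one by a pluriharmonic function on $U$, hence by an automorphism of $L$. We allow $L$ to depend on $t$, provided the corresponding sections of $\mathrm{Pic}^0$ converge. We then choose the $v$ to converge.

Given $t_j\to0$ and $b_j\to b\in U$, the *blow-up* is the passage to the coordinates $((z-b_j)/\sqrt{t_j},\,y)$. The limit space is $\mathbb C^m\times X_b$, and model connections converge to flat ones. By (F2), $\omega_{t_j}/t_j$ subconverges smoothly to a translation-invariant metric.

**Lemma 5.** Let $E$ be a sum of line bundles with model metrics. Suppose each summand is either trivial, or nontrivial on every fibre, including in the limit $t\to0$. Let $P_t$ be second-order linear operators on $E$, possibly depending on further parameters. Suppose every blow-up sequence of the $P_t$ subconverges smoothly to the Laplacian of a translation-invariant metric.

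Let $W_t$ be sections whose components in the trivial summands have fibre average zero. If $|W_t|\le C/t$ and $P_tW_t=O_{\exp}$, then $W_t=O_{\exp}$, uniformly in the parameters.

*Proof.* Fix $U'\Subset U$. We claim that for some $R$, all small $t$ and all $b\in U'$,
$$\sup_{X_b}|W_t|\le\tfrac12\sup_{X_{B(b,R\sqrt t)}}|W_t|+R\sup_{X_{B(b,R\sqrt t)}}|P_tW_t| .$$
Otherwise take counterexamples with $R_j\to\infty$ and $R_j\sqrt{t_j}\to0$, normalize the left side to be $1$, and blow up. Elliptic estimates give a nonzero bounded harmonic section of a flat unitary bundle on $\mathbb C^m\times X_b$. By Liouville's theorem on $\mathbb C^n$, it is parallel. The hypotheses on the summands and the averages force it to vanish, a contradiction.

Iterating the claim about $c/\sqrt t$ times gives the $C^0$ estimate. Schauder estimates give the others, at the cost of powers of $t$. ∎

**Proposition 6.** There are Kähler forms $\beta_t\to\omega_{can}$ on $U$, and a function $\rho$ independent of $t$, such that
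$$\omega_t=\beta_t+t\omega_F+O_{\exp},\qquad \psi_t=\rho+O_{\exp}.$$
The form $\omega_A+dd^c\rho$ is fibrewise flat. Model metrics satisfy $\Lambda_t\Theta=O_{\exp}$.

*Proof.* Write $\omega_t=t\omega_F+dd^c\Phi_t$ with $\Phi_t$ bounded. Each $\gamma\in\mathbb T$ preserves $\omega_F$ and $\mu$. So $W=(\gamma^*\Phi_t-\Phi_t)/t$ has fibre average zero and satisfies
$$dd^cW\wedge\sum_j\gamma^*\omega_t^j\wedge\omega_t^{n-1-j}=0 .$$
Lemma 5 gives $W=O_{\exp}$. Averaging over $\gamma$ gives $\Phi_t=\langle\Phi_t\rangle+O_{\exp}$, which yields both expansions with $\beta_t=dd^c\langle\Phi_t\rangle$. A model curvature $\sum da_j\wedge dy_j$ has zero trace with respect to $\beta_t+t\omega_F$. ∎

**Proposition 7.** Let $H_0=\bigoplus\kappa_i$ be a sum of model metrics on line bundles that are distinct on every fibre, including in the limit. If $H_0h$ is HYM for $\omega_t$ and $C^{-1}\le h\le C$, then
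$$h=\operatorname{diag}(e^{f_{i,t}})+O_{\exp},\qquad \Delta_{\beta_t}f_{i,t}=O_{\exp},$$
where the $f_{i,t}$ are bounded in $C^\infty_{loc}(U)$.

*Proof.* By (F5), every blow-up of $h$ subconverges smoothly. In a parallel frame on $\mathbb C^n$, the limit is a HYM metric bounded above and below. Applying (F5) on balls of radius $R\to\infty$ shows that it is constant. So $\nabla h\to0$ smoothly in every blow-up.

Let $\Lambda$ be the trace for $\beta_t/t+\omega_F$. By Proposition 6, the HYM equation gives
$$\Lambda\bar\partial\partial_0h-\Lambda(\bar\partial h\,h^{-1}\wedge\partial_0h)=O_{\exp}.$$
The left side is equivariant under $G=\mathbb T\times U(1)^r$. For $\gamma\in G$, subtract the equations for $\gamma^*h$ and $h$. This gives a linear equation for $W=\gamma^*h-h$. Each coefficient coming from the quadratic term contains $\nabla h$ or $\nabla\gamma^*h$, so it vanishes in blow-up limits. The diagonal entries of $W$ have fibre average zero.

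Lemma 5 gives $W=O_{\exp}$. Averaging over $G$ gives the first formula, and substituting it in the equation gives the second. The $f_{i,t}$ are bounded, so elliptic estimates on $U$ bound their derivatives. ∎

## 4. The translation barrier and the proof of Theorem 1

### Step 1: an algebraic section

First consider a single $V$. On $Y^\circ=X\times_BS^\circ$, with projection $q$ to $X$, there is a tautological line subbundle $L\subset q^*V$.

The map $a\mapsto\tau_a^*A\otimes A^{-1}$ is an isogeny from the abelian scheme of fibrewise translations to $\mathrm{Pic}^0$. Multiplication by some $k\ge1$ on $\mathrm{Pic}^0$ factors through it. Hence there is an algebraic fibrewise translation $\tau$ of $Y^\circ$ such that, with $q'=q\circ\tau$, the bundle
$$Q=q'^*A\otimes q^*A^{-1}$$
is fibrewise isomorphic to $L^k$. Thus $L^k\otimes Q^{-1}$ is pulled back from $S^\circ$. It is trivial over some affine open set $B'=\{s\ne0\}\subset B^\circ$, where $s\in H^0(B,\mathcal O(N))$. We may choose $B'$ to contain any given point of $B^\circ$.

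Take a normal projective compactification $Y$ of $Y^\circ$ to which $q$ and $q'$ extend. Replace $s$ by a high power and multiply the trivialization by it. We obtain
$$\sigma\in H^0\big(Y,\ q^*V^{\otimes k}\otimes Q^{-1}\otimes\mathcal O(N)\big),$$
which generates $L^k\otimes Q^{-1}\otimes\mathcal O(N)$ over $B'$.

For the sequence $V_j$ we can keep $N$ fixed. Indeed, the $V_j$ correspond to points $\alpha_j$ of a parameter scheme $T$ of finite type. After passing to a subsequence, we may assume that $T$ is an irreducible affine variety and that each proper closed subset contains $\alpha_j$ for only finitely many $j$. Perform the construction for $X\times T\to B\times T$ and restrict to $\alpha_j$. For large $j$ this gives $\sigma_j$ and $s_j\not\equiv0$.

A subsequence of the $[s_j]$ converges in $\mathbb PH^0(B,\mathcal O(N))$ to some $[s_\infty]$. We prove Theorem 1 over $B^*\cap\{s_\infty\neq0\}$. We drop the index $j$ and pass to subsequences freely.

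### Step 2: a global differential inequality

Give $A$ the metric $h_Ae^{-\varphi_t/t}$, whose curvature is $(\omega_t-\omega_B)/t$. Then
$$\Theta(Q)=(q'^*\omega_t-q^*\omega_t)/t .$$
In base coordinates $z$ and linear fibre coordinates $x$, the holomorphic volume form is $g(z)\,dz\wedge dx$. So $\tau$ preserves it, and $q'^*\omega_t^n=q^*\omega_t^n$. The arithmetic–geometric mean inequality gives $\Lambda_t\Theta(Q)\ge0$.

Put $u=\log|\sigma|^2$, using the HYM metric $H$ on $V$. The Bochner inequality and (F1) give, over $B'$,
$$\Delta_tu\ \ge\ \Lambda_t\Theta(Q)-N\Lambda_t\omega_B\ \ge\ -C. \tag{1}$$

Let $u_{(1)}\ge\dots\ge u_{(r)}$ be the values of $u$ over a point of $X_{B'}$. The sum $u_{(1)}+\dots+u_{(l)}$ is locally a maximum of sums of $l$ branches of $u$. Its Laplacian is therefore at least $-C$. It is bounded above for each $t$, since $Y$ is compact. Hence the inequality extends across the divisor $X\setminus X_{B'}$.

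Write the supremum of this sum as $M_1+\dots+M_l$. This defines constants $M_l$, which may depend on $t$. By (F4a),
$$\|u_{(l)}-M_l\|_{L^1(X,\mu)}\le C. \tag{2}$$

### Step 3: the diagonal entries

Fix a small ball $U\Subset B^*\cap\{s_\infty\ne0\}$, and let $u_1,\dots,u_r$ be the branches of $u$ on $X_U$. We claim that, after relabelling, each $u_l-M_l$ is locally bounded above and bounded in $L^1_{loc}$.

Suppose this is known for the indices less than $l$. For $i\ge l$, the definition of the constants gives
$$u_i-M_l\le-\sum_{j<l}(u_j-M_j).$$
By (1) and the mean value inequality, $u_i-M_l$ is locally bounded above. By (F2) and the weak Harnack inequality, along a subsequence it is either bounded in $L^1_{loc}$ or tends to $-\infty$ locally uniformly. Since $u_{(l)}\le\max_{i\ge l}u_i$, (2) shows that the first alternative holds for some $i\ge l$. Relabel that index as $l$. This proves the claim.

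Next we choose model metrics. On $X_U$, give $A$ a metric of curvature $\omega_F$ and give $\mathcal O(N)$ a flat metric. Requiring $|\sigma|=1$ then defines a metric on $L_i$ with curvature $(\tau_a^*\omega_F-\omega_F)/k$. Here $a:U\to\mathbb T$ is the translation on the $i$-th sheet.

This curvature is a mixed form plus the base form $a^*\omega_F/k$. The base form has a uniformly bounded potential, because the spectral covers converge. Removing it gives a model metric $\kappa_i$. By Proposition 6,
$$u_i=k\log(H|_{L_i}/\kappa_i)+O(1).$$

Multiply $\kappa_i$ by $e^{M_i/k}$, put $H_0=\bigoplus\kappa_i$, and write $H=H_0h$. Then each $\log h_{ii}$ is locally bounded above and bounded in $L^1_{loc}$. Since $h$ is positive definite, $h\le C$ locally.

### Step 4: the lower bound

We use the standard inequality from [UY]:
$$\Delta_t\operatorname{tr}h\ge c\,|h^{-1/2}\partial_0h|^2_{\omega_t}-C|\Lambda_t\Theta(H_0)|\operatorname{tr}h .$$
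Integrating it against a cutoff from the base gives $\int|\nabla h|^2_{\omega_t}d\mu\le C$ locally.

For $i\ne l$, the flat bundles $L_i\otimes L_l^{-1}$ on the fibres stay away from the trivial bundle. The fibrewise Poincaré inequality gives $\int|h_{il}|^2d\mu\le Ct$. Hence $\det h-\prod h_{ii}\to0$ in measure.

By Step 3, $\prod h_{ii}\ge c$ on a set of definite measure inside a fixed compact set. So $\det h\ge c/2$ somewhere in that compact set. The function $\log\det h$ is locally bounded above and has bounded Laplacian. By Harnack's inequality it is locally bounded. Therefore
$$C^{-1}\le h\le C\quad\text{locally on }X_U. \tag{3}$$

Proposition 7 now gives all three assertions over $U$. A diagonal argument and the usual patching of local gauges complete the proof of Theorem 1. ∎

## 5. Global bounds for a fixed bundle

**Proof of Theorem 2(1).** Stability follows from the usual adiabatic argument [FMW]. Let $\mathcal F\subset V$ be saturated and of intermediate rank. Its $A$-degree on a general fibre is at most $-1$. Indeed, degree zero would make it a sum of some of the $L_i$, contradicting the irreducibility of $S$.

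Embed $V$ in a sum of copies of a power of $A$. This bounds the numbers $c_1(\mathcal F)\cdot[\omega_B]^j\cdot A^{n-1-j}$ above, independently of $\mathcal F$. Thus $\deg_{\omega_t}\mathcal F\le-t^{d-1}+Ct^d<0$ for small $t$, and $H_t$ exists by [UY].

Apply §4 to the constant sequence $V$. By (3), $u$ has bounded oscillation on each local sheet, and $u-M_1$ is bounded on one of them. The cover is connected, so $u-M_1$ is locally bounded over $B'$. Hence $e^{-M_1/k}H_t$ is locally bounded above and below. Since $\det H_t$ is fixed, $M_1$ is bounded.

This holds along a subsequence of any sequence $t\to0$, so the bounds hold for all small $t$. The sets $B'$ cover $B^\circ$, and Proposition 7 finishes the proof. ∎

From now on fix $s$ with $|s|\le1$. Put $B'=\{s\neq0\}$ and $\lambda=1-\log|s|^2$. Every power of $\lambda$ is $\mu$-integrable. Fix a smooth metric $K$ on $V$.

**Lemma 8.** The functions $\log\operatorname{tr}(K^{-1}H_t+H_t^{-1}K)$ are bounded in $L^1(X,\mu)$. Every subsequential limit $H_\infty$ satisfies
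$$\big|\langle\log(H_\infty/K)|_{L_i}\rangle\big|\le C\lambda .$$

*Proof.* The flat metric $\omega_F|_{X_b}$ is, up to a constant, the Hodge metric on $H_1(X_b,\mathbb R)$. Apply the Hodge norm estimates [CKS] on a normal crossings compactification of $B'$. They show that its diameter $\delta(b)$ is at most $C\lambda^{N'}$ for some $N'$.

On $X_b$, the form $dd^c\psi_t=\omega_t/t-\omega_A$ is a difference of positive forms in a fixed class. Its flat trace is therefore bounded in $L^1$. By (F4b) on the fibre,
$$\langle|\psi_t|\rangle\le C\delta^2,\qquad\langle|\nabla^{\mathrm{fibre}}\psi_t|_{\omega_F}\rangle\le C\delta. \tag{4}$$
Both right sides are integrable.

We have shown that $u\le M_1\le C$. By definition,
$$u=k\log(H_t/K)|_L+\log|\sigma|^2_{K,h_A}+q'^*\psi_t-q^*\psi_t. \tag{5}$$
The middle term is $O(\lambda)$, because $\sigma$ vanishes only where $s$ does. The projections $V\to L_i$ are algebraic over $B'$, so their $K$-norms are at most $e^{C\lambda}$. Hence
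$$\log\operatorname{tr}(K^{-1}H_t)\le C\lambda+\sum_{\text{sheets}}\big(|q'^*\psi_t|+|q^*\psi_t|\big).$$
The right side is bounded in $L^1$, since $\tau$ preserves $\mu$. The determinant is fixed, so the first assertion follows.

Put $a_i=\langle\log(H_\infty/K)|_{L_i}\rangle$. Averaging (5) over a fibre cancels the $\psi_t$ terms and gives $a_i\le C\lambda$. The splitting is $H_\infty$-orthogonal, so the bound on the projections gives
$$\sum_i a_i=\Big\langle\log\frac{\det H_\infty}{\prod_i K|_{L_i}}\Big\rangle\ge-C\lambda .$$
Thus $|a_i|\le C\lambda$. ∎

## 6. Three linear lemmas

**Lemma 9.** Let $w$ be $\omega_{can}$-harmonic on a connected finite unramified cover of $B'$, with $|w|\le C\lambda$. Suppose that $w$ is bounded over a neighbourhood of each point of $B\setminus\Gamma$, where $\Gamma$ is a subvariety of codimension at least two. Then $w$ is constant.

*Proof.* The function $f=\sum_{\text{sheets}}\sqrt{1+w^2}$ is subharmonic on $B'$, and strictly so wherever some branch has $dw\ne0$. Take a cutoff $\eta$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Since $dd^c\lambda=N\omega_B$ on $B'$, integration by parts gives
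$$\int\eta(\lambda/T)\,dd^cf\wedge\omega_{can}^{m-1}\le C\int\frac fT\,d\mathfrak m_T, \tag{6}$$
where
$$\mathfrak m_T=1_{\{T\le\lambda\le2T\}}\,\big(T^{-1}i\partial\lambda\wedge\bar\partial\lambda+\omega_B\big)\wedge\omega_{can}^{m-1}.$$

Choose a smooth convex function $\vartheta$ with $\vartheta(x)=-x$ for $x\le\frac12$, with $\vartheta''>0$ on $[1,2]$, and constant for $x\ge3$. The functions $T\vartheta(\lambda/T)$ are $N\omega_B$-plurisubharmonic and decrease to $-\lambda$. By monotone continuity of Bedford–Taylor products [De], applied on a resolution of $B$,
$$\mathfrak m_T\le C\big((N+1)\omega_B+dd^c\,T\vartheta(\lambda/T)\big)\wedge\omega_{can}^{m-1}\ \rightharpoonup\ C(\omega_B+[\operatorname{div}s])\wedge\omega_{can}^{m-1}.$$
The limit has no mass on $\Gamma$, because $\omega_{can}$ has bounded potentials.

On the support of $\mathfrak m_T$, the function $f/T$ is bounded. It tends to zero uniformly outside any neighbourhood of $\Gamma$. So the right side of (6) tends to zero, and $dw=0$. ∎

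We write $\operatorname{Tr}$ for the sum over the sheets of a cover.

**Lemma 10.** Let $\tilde U\to U$ be the cover $\zeta^e=z_1$ of a polydisc with a smooth Kähler metric. Let $w$ be harmonic on $\tilde U\setminus\{\zeta=0\}$, with $w=O(1+|\log|z_1||)$ and $\operatorname{Tr}w$ bounded. Then $w$ is locally bounded on $\tilde U$.

*Proof.* Subtracting $\operatorname{Tr}w/e$, we may assume $\operatorname{Tr}w=0$. Then $w$ has mean zero on each circle $|\zeta|=\mathrm{const}$.

Let $\eta=\chi\cdot\min(1,(|z_1|/\varepsilon)^\alpha)$, where $\chi$ is a rotation-invariant cutoff. Caccioppoli's inequality, followed by Wirtinger's inequality on the circles, gives
$$\int\eta^2|\nabla w|^2\le C+C\alpha^2\int\frac{\eta^2w^2}{|z_1|^2}\le C+C'\alpha^2\int\eta^2|\nabla w|^2 .$$
The integrals are finite and there is no boundary term, since $|\nabla w|\le C(1+|\log|z_1||)/|z_1|$.

Fix $\alpha$ small and let $\varepsilon\to0$. This shows that $w$ has locally finite energy. In the coordinate $|z_1|e^{i\arg\zeta}$, the metric on $\tilde U$ is uniformly equivalent to the Euclidean one, and $\{\zeta=0\}$ has capacity zero. So $w$ is a weak solution of a uniformly elliptic equation in divergence form. By De Giorgi–Nash–Moser it is locally bounded. ∎

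The third lemma supplies comparison metrics at singular fibres.

**Lemma 11.** Let $b$ be a general point of a component $D$ of $\operatorname{div}s$. Let $M$ be a line bundle near $X_b$ that lies in $\mathrm{Pic}^0$ on the smooth fibres. Fix a smooth metric $\kappa$ on $M$. Over a small ball $U\ni b$ there are smooth metrics $\kappa_t$ on $M$ such that:

* (a) $|\Lambda_t\Theta(\kappa_t)|\le C$;
* (b) $\log(\kappa_t/\kappa)$ is bounded in $L^1(X_U,\mu)$;
* (c) $\langle\log(\kappa_t/\kappa)\rangle$ converges as a distribution on $U\setminus D$ as $t\to0$.

*Proof.* These properties pass to tensor products, duals and roots. We reduce to two cases.

**Reduction.** By generic smoothness, the preimage $X_{\mathbb D}$ of a small disc transverse to $D$ at $b$ is smooth. Also, the components of $X_b$ correspond to the components $Z_i$ of $\pi^{-1}(D\cap U)$.

The kernel of the specialization map from $H^2(X_b,\mathbb Q)$ to the cohomology of a nearby fibre of $X_{\mathbb D}$ is spanned by the classes of these components. This is the Clemens–Schmid sequence [Cl]; one passes to a semistable reduction and pushes forward. So, after shrinking $U$, some $M^{k'}(-\sum n_iZ_i)$ with $k'>0$ is topologically trivial. It suffices to treat topologically trivial bundles and the bundles $\mathcal O(Z_i)$.

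**Case 1: $M=(\underline{\mathbb C},\bar\partial+\alpha)$, with $\alpha$ a smooth $\bar\partial$-closed $(0,1)$-form.** Over $U\setminus D$ there is a unique vertical holomorphic vector field $v$ with $[\iota_v\omega_A]=[\alpha]$ on each fibre. We show that $v$ extends to $X_U$ (compare [Ta]).

On a smooth fibre, $\iota_v\omega_F$ is antiholomorphic. It is thus the harmonic representative of $[\alpha]$ for every Kähler metric, and its $L^2$ norm depends only on the Kähler class. Also, $\omega_F$ is the translation average of $\omega_A$ on the fibre. Therefore
$$\langle|v|^2_{\omega_A}\rangle=|v|^2_{\omega_F}\le C\int_{X_z}|\alpha|^2_{\omega_A}\,\omega_A^d\le C. \tag{7}$$
So $v\in L^2(X_U)$, and $v$ extends holomorphically. The sheaf $R^1\pi_*\mathcal O_X=R^1\pi_*K_X$ is torsion-free [Ko]. After shrinking $U$, we may therefore assume $\alpha=\iota_v\omega_A$.

The standard metric on $\underline{\mathbb C}$ now has curvature $\mathcal L_\xi\omega_A$, where $\xi=\frac i{2\pi}(v-\bar v)$. Let $\kappa_t$ be this metric multiplied by $e^{-\xi(\psi_t)}$. Its curvature is $\mathcal L_\xi\omega_t/t$. This has zero trace because $\mathcal L_\xi\mu=0$, which gives (a). Property (b) follows from (4) and (7). Property (c) holds because $\langle\xi(\psi_t)\rangle=0$.

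**Case 2: $M=\mathcal O(Z)$, with $Z=Z_i$.** Take a cutoff $\chi$ on $U$ equal to $1$ near $b$, and put
$$\nu_t=n\,\chi\,[Z]\wedge\omega_t^{n-1}/\mathrm{vol}_t .$$
These measures have bounded mass, since $Z\le\pi^*\operatorname{div}s$. Solve on $X$
$$(\Delta_tG_t)\,\mu=\nu_t-\nu_t(X)\mu,\qquad\int G_t\,d\mu=0 .$$
Where $\chi=1$, define $\kappa_t$ by $|s_Z|^2_{\kappa_t}=e^{G_t}$, with $s_Z$ the canonical section. This metric is smooth and has $\Lambda_t\Theta=\nu_t(X)$. That gives (a), and (F4b) gives (b).

For (c), take $g\in C_c^\infty(B')$ and solve $\Delta_tf_t=g-\int g\,d\mu$ with $\int f_t\,d\mu=0$. Then $\int gG_t\,d\mu=\int f_t\,d\nu_t$. It suffices to show that $f_t$ converges uniformly to a continuous function on $B$, and that $\pi_*\nu_t$ converges weakly.

By (F4b), the $f_t$ are uniformly bounded and uniformly Lipschitz for $\omega_t$. By (F3), they subconverge uniformly to continuous functions $f$ on $B$. Proposition 6 gives $\Delta_t\chi'\to\Delta_{can}\chi'$ uniformly for $\chi'\in C_c^\infty(B')$. So each limit has mean zero and solves $\Delta_{can}f=g-\int g\,d\mu$ on $B'$. By Lemma 9 the limit is unique.

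For the measures, we first note that $\varphi_t\to\varphi_0$ uniformly. Hartogs' lemma gives $\limsup\,\sup(\varphi_t-\varphi_0)\le0$. For the other bound, choose $\phi$ smooth on $B$ with $|\phi-\varphi_0|<\varepsilon$. Then $\Delta_t(\phi-\varphi_t)\ge-C_\varepsilon$, so (F4c) gives
$$\phi-\varphi_t-\varepsilon\le C_\varrho\|\varphi_0-\varphi_t\|_{L^1}+CC_\varepsilon\varrho^2 .$$
Let $t$, then $\varrho$, then $\varepsilon$ tend to zero.

Now, for $\chi'\in C^\infty_c(U)$, put
$$J_t(\varphi)=\mathrm{vol}_t^{-1}\int_Z\chi'\,(\omega_B+t\omega_A+dd^c\varphi)^{n-1}.$$
Integrate by parts and use $\pm dd^c\chi'\le C\omega_B$ and $Z\le\pi^*\operatorname{div}s$. This gives
$$|J_t(\varphi_t)-J_t(\varphi_0)|\le C\|\varphi_t-\varphi_0\|_\infty\frac{[\omega_B]^2\cdot[\omega_t]^{n-2}}{[\omega_t]^n}\longrightarrow0 .$$
Finally, $J_t(\varphi_0)$ is a bounded rational function of $t\in(0,1]$, so it converges as $t\to0$. Hence $\pi_*\nu_t$ converges. ∎

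## 7. Uniqueness and identification of the limit

**Proof of Theorem 2(2).** Let $H_\infty$ and $H'_\infty$ be two subsequential limits. Both are semi-flat HYM. So $H'_\infty=e^wH_\infty$ on $L$, where $w$ is a harmonic function on $p^{-1}(B')$. By Lemma 8, $|w|\le C\lambda$.

Let $b$ be a general point of a component $D$ of $\operatorname{div}s$, and let $U\ni b$ be small. Since $S$ is smooth in codimension one, each component $\tilde U$ of $p^{-1}(U)$ is a cover $\zeta^e=z_1$. Its characteristic function is an idempotent of $\pi_*\mathcal End\,V$. It therefore defines a direct summand $V'$ of $V$ on all of $X_U$, of rank $e$. The line bundle $M=\det V'$ is a direct summand of $\Lambda^eV$.

Take $\kappa_t$ from Lemma 11. The induced metrics on $\Lambda^eV$ and $\Lambda^eV^*$ are HYM, and curvature decreases in subbundles. So both
$$\log\big(H_t|_M/\kappa_t\big)\qquad\text{and}\qquad\log\big(H_t^*|_{M^{-1}}\cdot\kappa_t\big)$$
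have Laplacian at least $-C$ on $X_U$. Their positive parts are bounded in $L^1$, by Lemmas 8 and 11. Since $\omega_t\ge c\,\omega_B$, the set $X_U$ contains balls of a fixed radius around all points near $X_b$. By (F4c), both functions are bounded above near $X_b$, uniformly in $t$.

The splitting is orthogonal for $H_\infty$, so $H_\infty^*|_{M^{-1}}=(H_\infty|_M)^{-1}$. Averaging over fibres and passing to the limit gives, near $b$,
$$\Big|\langle\log(H_\infty|_M/\kappa)\rangle-\lim_{t\to0}\langle\log(\kappa_t/\kappa)\rangle\Big|\le C. \tag{8}$$
The same holds for $H'_\infty$, with the same second term. Hence the trace of $w$ over $\tilde U\to U$ is bounded near $b$.

If $e=1$, then $w$ itself is bounded. If $e>1$, then by hypothesis either $\omega_{can}$ is smooth at $b$, or $m=1$ and harmonicity is independent of the metric. In both cases Lemma 10 shows that $w$ is bounded.

Thus $w$ is locally bounded off a subvariety of codimension two. By Lemma 9 it is constant. The determinants agree, so $w=0$. ∎

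**Proof of Theorem 4.** The $\mathcal O_S$-module $\mathcal N$ is locally free over $B$ and $S$ is smooth, so $\mathcal N$ is a line bundle.

The metrics $\omega_t$ do not depend on $h_A$, so choose $h_A$ invariant under inversion. Then $\rho$ is even. The leaves are orthogonal to the fibres for the invariant form $\omega_A+dd^c\rho$, so the fixed section $\Sigma$ is a leaf. Hence $h_{\mathcal N}$ has zero mean curvature.

*Growth.* We use Tate's telescoping argument. After shrinking $B'$, we have $[2]^*A\cong A^4$ over $B'$, and $g=\log([2]^*h_A/h_A^4)$ is $O(\lambda)$. The metric $h_A\exp\big(\sum_{j\ge0}4^{-j-1}g\circ[2]^j\big)$ has translation-invariant curvature on the fibres. So $\rho=O(\lambda)$.

The limit of $u$ is constant on fibres. By (5), $\log(H_\infty/K)|_L$ therefore differs from its fibre average by $O(\lambda)$. Lemma 8 now gives $f=O(\lambda)$.

*Boundedness.* Keep the notation of the previous proof. The fibres are irreducible, so only Case 1 of Lemma 11 is needed. There $\kappa_t$ tends to a fibrewise flat metric, which equals a smooth metric times $e^{-\xi(\rho)/k'}$. By (8), $H_\infty|_M$ is comparable to this limit. The function $\xi(\rho)$ is odd, so it vanishes on $\Sigma$. Hence $\det(H_\infty|_{V'})$ is bounded above and below along $\Sigma$.

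Let $\mathbf n$ be a frame of $\mathcal N$ on $\tilde U$, and put $w=\log\big(|\zeta|^{e-1}|\mathbf n|^2_{h_{\mathcal N}}\big)$. By Vandermonde's formula, the frame $\mathbf n,\zeta\mathbf n,\dots,\zeta^{e-1}\mathbf n$ of $V'|_\Sigma$ has Gram determinant equal to a constant times $\exp(\operatorname{Tr}w)$. So $\operatorname{Tr}w$ is bounded, and as before $w$ is bounded. Since $s_R$ is locally $\zeta^{e-1}$, $f$ is bounded there.

Uniqueness follows from Lemma 9. When $m=1$, the bounded harmonic function $w$ extends across $\zeta=0$, which gives the last assertion. ∎

## 8. The exponential rate

**Proof of Theorem 3.** Here $d=n-1$. Define $w_t=\langle\log(H_t/H_\infty)|_L\rangle$ on $S^\circ$. Theorem 2 and Proposition 7 give
$$H_t=e^{w_t}H_\infty+O_{\exp},\qquad dd^cw_t=O_{\exp},\qquad \operatorname{Tr}w_t=O_{\exp},$$
and $w_t\to0$ in $C^\infty_{loc}$. We control $w_t$ around the punctures by an exact identity of Futaki type.

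Let $U$ be a small disc around a point $b\notin B^\circ$. Let $\chi\in C_c^\infty(U)$ equal $1$ near $b$. Choose a smooth metric $K$ on $V|_{X_U}$ that equals $H_\infty$ near $\operatorname{supp}d\chi$, and write $H_t=Kh$.

A bounded holomorphic function $\phi$ on $p^{-1}(U)$ is an endomorphism of $V|_{X_U}$. The form $\alpha=\operatorname{tr}(\phi F_K)$ is $\bar\partial$-closed, and
$$\operatorname{tr}(\phi F_{H_t})=\alpha+\bar\partial\operatorname{tr}(\phi h^{-1}\partial_Kh).$$
Multiply by $\chi(\omega_t/t)^d$ and integrate. The left side contributes zero by the HYM equation, so
$$I_t:=\int\chi\,\alpha\wedge(\omega_t/t)^d=\deg(A|_{X_z})\int_{p^{-1}(U)}\phi\,\bar\partial\chi\wedge\partial w_t+O_{\exp}. \tag{9}$$
Here $X_z$ is a general fibre. All errors are uniform for $\sup|\phi|\le1$.

Choose $\theta\in C_c^\infty(U\setminus\{b\})$ equal to $1$ near $\operatorname{supp}d\chi$. By Stokes' theorem, $I_t$ does not change if we replace $\varphi_t$ by $\theta\varphi_t$. By Proposition 6, this replaces $\omega_t/t$ by
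$$\omega_A+dd^c(\theta\rho)+\beta'_t+O_{\exp},$$
where $\beta'_t=O(1/t)$ is a form on $U$.

The form $\beta'_t$ contributes nothing to $I_t$. Its square vanishes, and $\alpha$ is $\bar\partial$-exact on the fibres over $U\setminus\{b\}$, where $V$ has a flat metric. So $I_t=I+O_{\exp}$ with $I$ independent of $t$. Since $w_t\to0$, (9) forces $I=0$. Therefore
$$\Big|\int_{p^{-1}(U)}\phi\,\bar\partial\chi\wedge\partial w_t\Big|\le Ce^{-c/\sqrt t}\sup|\phi|. \tag{10}$$

Let $x,x'$ lie in a given compact subset of $S^\circ$. Choose discs $U$ around all points of $B\setminus B^\circ$, with closures disjoint from each other and from the image of this set. Put $\eta=1-\sum\chi$, and solve $dd^cG=\delta_x-\delta_{x'}$ on $S$ with $G$ of mean zero. Then
$$w_t(x)-w_t(x')=\int_SG\,dd^c(\eta w_t).$$
The term $\int G\eta\,dd^cw_t$ is $O_{\exp}$. The other terms are supported over the discs. There $G=\phi+\bar\phi$ with $\phi$ holomorphic and uniformly bounded.

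By Stokes' theorem,
$$\int\phi\,(w_t\,\partial\bar\partial\eta+\partial\eta\wedge\bar\partial w_t)=0 .$$
What remains is a multiple of the integral in (10), plus its conjugate. So $w_t(x)-w_t(x')$ is exponentially small, uniformly on compact sets. Since $\operatorname{Tr}w_t$ and $dd^cw_t$ are $O_{\exp}$, we conclude that $w_t=O_{\exp}$. ∎

## References

* [BS] S. Bando, Y.-T. Siu, *Stable sheaves and Einstein–Hermitian metrics*, in Geometry and Analysis on Complex Manifolds, World Scientific, 1994.
* [CKS] E. Cattani, A. Kaplan, W. Schmid, *Degeneration of Hodge structures*, Ann. of Math. 123 (1986).
* [Cl] C. H. Clemens, *Degeneration of Kähler manifolds*, Duke Math. J. 44 (1977).
* [De] J.-P. Demailly, *Complex Analytic and Differential Geometry*, Chapter III.
* [DJ] V. Datar, A. Jacob, *Hermitian-Yang-Mills connections on collapsing elliptically fibered K3 surfaces*, arXiv:1710.03898.
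* [DJZ] V. Datar, A. Jacob, Y. Zhang, *Adiabatic limits of anti-self-dual connections on collapsed K3 surfaces*, arXiv:1809.08583.
* [DP] J.-P. Demailly, N. Pali, *Degenerate complex Monge–Ampère equations over compact Kähler manifolds*, Internat. J. Math. 21 (2010).
* [DZ] S. Dinew, Z. Zhang, *On stability and continuity of bounded solutions of degenerate complex Monge–Ampère equations over compact Kähler manifolds*, Adv. Math. 225 (2010).
* [EGZ] P. Eyssidieux, V. Guedj, A. Zeriahi, *A priori $L^\infty$-estimates for degenerate complex Monge–Ampère equations*, IMRN (2008).
* [Fk] K. Fukaya, *Multivalued Morse theory, asymptotic analysis and mirror symmetry*, Proc. Sympos. Pure Math. 73 (2005).
* [FMW] R. Friedman, J. Morgan, E. Witten, *Vector bundles and F theory*, Comm. Math. Phys. 187 (1997); *Vector bundles over elliptic fibrations*, J. Algebraic Geom. 8 (1999).
* [Fu] J. Fu, *Limiting behavior of a class of Hermitian Yang–Mills metrics, I*, arXiv:1203.2986.
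* [FZ] J. Fu, D. Zhang, *Limiting behavior of a class of Hermitian Yang–Mills metrics, II: exponential approximation*, arXiv:2608.29554.
* [GTZ] M. Gross, V. Tosatti, Y. Zhang, *Collapsing of abelian fibered Calabi–Yau manifolds*, Duke Math. J. 162 (2013).
* [JW] A. Jacob, T. Walpuski, *Hermitian Yang–Mills metrics on reflexive sheaves over asymptotically cylindrical Kähler manifolds*, Comm. PDE 43 (2018).
* [Ko] J. Kollár, *Higher direct images of dualizing sheaves I*, Ann. of Math. 123 (1986).
* [LS] P. Li, R. Schoen, *$L^p$ and mean value properties of subharmonic functions on Riemannian manifolds*, Acta Math. 153 (1984).
* [LY] P. Li, S.-T. Yau, *On the parabolic kernel of the Schrödinger operator*, Acta Math. 156 (1986).
* [MS] T. Mochizuki, S. Szabó, *Asymptotic behaviour of large-scale solutions of Hitchin's equations in higher rank*, arXiv:2303.04913.
* [MSWW] R. Mazzeo, J. Swoboda, H. Weiss, F. Witt, *Ends of the moduli space of Higgs bundles*, Duke Math. J. 165 (2016).
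* [Ni] T. Nishinou, *Convergence of Hermitian-Yang-Mills connections on Kähler surfaces and mirror symmetry*, arXiv:math/0301324.
* [STZ] J. Song, G. Tian, Z. Zhang, *Collapsing behavior of Ricci-flat Kähler metrics and long time solutions of the Kähler–Ricci flow*, arXiv:1904.08345.
* [Sz] G. Székelyhidi, *Gromov–Hausdorff limits of collapsing Calabi–Yau fibrations*, arXiv:2505.14939.
* [Ta] K. Takegoshi, *Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper Kähler morphisms*, Math. Ann. 303 (1995).
* [To1] V. Tosatti, *Limits of Calabi–Yau metrics when the Kähler class degenerates*, J. Eur. Math. Soc. 11 (2009).
* [To2] V. Tosatti, *Adiabatic limits of Ricci-flat Kähler metrics*, J. Differential Geom. 84 (2010).
* [UY] K. Uhlenbeck, S.-T. Yau, *On the existence of Hermitian-Yang-Mills connections in stable vector bundles*, Comm. Pure Appl. Math. 39 (1986).
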